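# Berry–Esseen bounds without stabilization: Betti numbers, total persistence and minimal spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Berry–Esseen theorem for the Betti numbers of the random connection complex on an arbitrary Borel space, in every degree and with no percolation assumption. The bound is averaged over the intensity and has the optimal order. Averaging is necessary, since the central limit theorem can fail at exceptional intensities. The same method gives the rate $n^{-1/2}$ for the minimal spanning tree of a Poisson process in a cube of volume $n$, in every dimension $d\ge2$. For $d\ge3$ the best previous rate was logarithmic. The main tool is a second-order Poincaré inequality that is linear in the second differences.

## 1. Background and results

For a random variable $F$ of positive finite variance, let $d_K(F)$ and $d_W(F)$ be the Kolmogorov and Wasserstein distances between $(F-\mathbb EF)/\sqrt{\operatorname{Var}F}$ and a standard normal variable. Constants $c,C>0$ may change from line to line, but never depend on the size of the window. Balls $B(x,r)$ are closed.

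### 1.1 Betti numbers

Let $\mu$ be a finite diffuse measure on a Borel space $\mathbb X$, the observation window, and put $n=\mu(\mathbb X)$. Let $\eta_\lambda$ be a Poisson process of intensity $\lambda\mu$. Fix symmetric measurable functions $\varphi_j:\mathbb X^{j+1}\to[0,1]$, and give each nonempty finite set $\rho$ of points an independent uniform mark $U_\rho\in[0,1]$. A nonempty subset of a finite set $V$ is a simplex of $\Delta(V)$ if each of its subsets $\rho$ with $|\rho|\ge2$ satisfies $U_\rho\le\varphi_{|\rho|-1}(\rho)$.

This is the random connection complex of Pabst [18]. It includes the Čech and Vietoris–Rips complexes. Under integrability and nondegeneracy conditions, Pabst proved a central limit theorem (CLT) with rate $n^{-1/2}$ for its Euler characteristic, which is a sum of local terms.

Betti numbers are not local, and much less is known about them. In Euclidean space, CLTs without rates were proved by Yogeshwaran, Subag and Adler [23], and extended in [3, 9, 19, 21]. The general theorems that give the rate $n^{-1/2}$ [13, 22] require quantitative decay of long-range influences. Such decay is available, for example, below the percolation threshold. For $\beta_0$ of the Boolean model at any intensity, slower rates are in [11]. I know of no previous rate covering all degrees without a percolation restriction.

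Fix $k\ge0$ and a coefficient field. Write
$$\beta(\lambda)=\beta_k(\Delta(\eta_\lambda)),\qquad \sigma_\lambda^2=\operatorname{Var}\beta(\lambda),\qquad \nu=\sup_x\int\varphi_1(x,y)\,\mu(dy).$$
Let $\deg(x)$ be the number of simplices of dimension $k$ or $k+1$ that contain $x$.

**Theorem 1.**

**(a)** *For every space, all connection functions and every $b>0$,*
$$\frac1b\int_0^b\sigma_\lambda^3\,d_W(\beta(\lambda))\,d\lambda\le16\,\mathbb E\sum_{x\in\eta_{2b}}\deg(x)^3 .$$
*The integrand is read as $0$ if $\sigma_\lambda=0$. The right side is at most $C(k,b,\nu)\,n$.*

**(b)** *In Euclidean or hyperbolic space, fix connection functions invariant under a transitive group of isometries, with $\varphi_1$ of bounded range. Assume that $\beta_k$ is nonzero with positive probability in some ball. Let $\mathbb X$ be a ball or a Euclidean cube, let $\mu$ be volume, and let $0<a<b$. For large $n$,*
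$$\int_a^b\big(d_K(\beta(\lambda))+d_W(\beta(\lambda))\big)\,d\lambda\le Cn^{-1/2},$$
*while $d_K(\beta(\lambda))\ge cn^{-1/2}$ for every $\lambda\in[a,b]$.*

**(c)** *Every sequence of models with $\nu$ bounded and $n\to\infty$ has a subsequence along which $d_W(\beta(\lambda))\to0$ for all but countably many of the $\lambda$ with $\liminf\sigma_\lambda^2/n>0$.*

**(d)** *There is a sequence of models with $\nu$ bounded and $n\to\infty$ such that, for $k=2$ and the field $\mathbb F_2$, we have $\sigma_1^2\ge cn$ but $d_K(\beta(1))\ge1/4$.*

In (b), take windows whose volumes $n_j$ grow geometrically. Then $\sum_jj^{-1-\varepsilon}\sqrt{n_j}\,d_K$ is integrable in $\lambda$. So almost every fixed intensity has the rate $n_j^{-1/2}(\log n_j)^{1+\varepsilon}$.

### 1.2 Functionals with no exceptional intensities

The averaging disappears for functionals that integrate over a filtration. Let $d\ge2$, $W=[0,L]^d$ and $n=L^d$, and let $\eta$ be a unit-intensity Poisson process on $W$. Other intensities follow by scaling.

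For $p>0$ let $M=\sum_e|e|^p$, summed over the edges of the Euclidean minimal spanning tree of $\eta$. Kesten and Lee [10] proved the CLT for $M$ (see also Alexander [2] for the plane) and asked for an error estimate. The best estimates I know are those of Chatterjee and Sen [5], extended in [11]. For $p=1$ they give
$$L^{-\xi}\ \text{ for some }\xi>0\quad(d=2),\qquad\qquad(\log L)^{-d/4+\varepsilon}\quad(d\ge3).$$
They remark that "the question of optimal error bounds is probably very difficult". We obtain the classical rate for a sum of $n$ independent variables.

**Theorem 2.** *For all $d\ge2$, $p>0$ and $L\ge1$,*
$$d_K(M)+d_W(M)\le C(d,p)\,n^{-1/2}.$$

Next let $K_r(V)$ be either the Rips complex (simplices of diameter at most $r$) or the Čech complex (balls of radius $r/2$). The total length of the degree-$k$ persistence barcode in $[0,R]$ is
$$P=\int_0^R\beta_k(K_r(\eta))\,dr .$$

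**Theorem 3.** *Fix any $k\ge0$ and $R>0$ such that $P$ is nonzero with positive probability in some window. For large $L$,*
$$d_K(P)+d_W(P)\le C\,(\log n)^{1/d}\,n^{-1/2}.$$

Independent weights require no geometry at all.

**Theorem 4.** *Give the $m$ elements of a matroid of rank $q\ge1$ independent uniform weights in $[0,1]$. The minimal weight $X$ of a basis satisfies*
$$d_W(X)\le\frac{4q}{(\operatorname{Var}X)^{3/2}},\qquad \operatorname{Var}X\ge\frac{q^3}{128m^2}.$$

This gives the rate $m^{-1/2}$ whenever $q\ge cm$. It covers minimal spanning trees on all connected graphs of bounded average degree, and minimal spanning acycles in complexes of bounded degree. For a box in $\mathbb Z^d$ with uniform weights, it improves the bound $o(L^{-1/6}(\log L)^{1/4})$ of [5] to $O(L^{-d/2})$.

Matching lower bounds are proved here only for Theorem 1(b).

### 1.3 Method

Second-order Poincaré inequalities [13] involve fractional powers of the probability that two added points interact. Proposition 6 below is instead linear in the interaction. Betti numbers are differences of supermodular functions. For such a function the total interaction is the second derivative of the mean in the intensity, and its integral is controlled by a first derivative. No decay estimate near a critical point is needed.

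Several ingredients have precedents. Combining Stein's method with covariance identities follows [4, 13], and iterated integration by parts is used in [17]. Controlling covariances through monotonicity is in the spirit of Newman [16], and averaging a second derivative over a parameter is familiar from [8]. Sections 4 and 5 compare two kinds of pivotality, in the spirit of Aizenman and Grimmett [1].

## 2. A second-order inequality in $L^1$

A *functional* is a measurable function $F(V)$ of a finite set $V\subset\mathbb X$ and the marks of its subsets, with $|F(V)|\le C(1+|V|)^C$. Each formula below involves only finitely many marks, and a given set carries the same mark wherever it occurs. Write $V+x=V\cup\{x\}$ and, as in [18],
$$D_xF(V)=F(V+x)-F(V),\qquad D^2_{xy}F=D_xD_yF .$$
In this section and the next, $dx$ means $\mu(dx)$. Differentiating the Poisson series gives Russo's formula
$$\frac{d}{d\lambda}\mathbb EF(\eta_\lambda)=\int\mathbb ED_xF(\eta_\lambda)\,dx.\tag{1}$$
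We also use the Mecke formula; see [14] for both.

For $t\in[0,1]$, a *$t$-pair* is $(\eta,\eta')=(\pi_0\cup\pi_1,\pi_0\cup\pi_2)$, where $\pi_0,\pi_1,\pi_2$ are independent Poisson processes of intensities $t\mu,(1-t)\mu,(1-t)\mu$. The following is a version of a standard identity (see [14, Ch. 20] and [12]).

**Lemma 5.** *With $(\eta,\eta')$ a $t$-pair inside the integral,*
$$\operatorname{Cov}(F(\eta),G(\eta))=\int_0^1\!\!\int\mathbb E[D_xF(\eta)\,D_xG(\eta')]\,dx\,dt .$$
*In particular, $\operatorname{Var}F\le\int\mathbb E(D_xF)^2dx$.*

*Proof.* The function $t\mapsto\mathbb E[F(\eta)G(\eta')]$ equals $\mathbb E[FG]$ at $1$. It equals $\mathbb EF\,\mathbb EG$ at $0$, because disjoint configurations use disjoint families of marks. Write $F^x=F(\eta+x)$ and $G^x=G(\eta'+x)$. Applying (1) to each $\pi_i$, the derivative is
$$\int\mathbb E\big[(F^xG^x-FG)-(F^xG-FG)-(FG^x-FG)\big]dx=\int\mathbb E[D_xF(\eta)\,D_xG(\eta')]\,dx.\qquad\square$$

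The proof is unchanged if the points carry colours, or if one of the two functionals also uses marks of sets containing a fixed extra point.

Define
$$\mathcal E(F)=\sup_g\big|\mathbb E[(F-\mathbb EF)g(F)]-\operatorname{Var}F\;\mathbb Eg'(F)\big|,$$
where $g$ ranges over functions with 1-Lipschitz derivative. For a 1-Lipschitz test function, the solution of Stein's equation has a 2-Lipschitz derivative [6, Lemma 2.4]. Rescaling gives
$$d_W(F)\le2\,\mathcal E(F)/(\operatorname{Var}F)^{3/2}.\tag{2}$$

**Proposition 6.** *We have $\mathcal E(F)\le\frac12\Lambda(F)+\frac32\Gamma(F)$, where*
$$\Lambda(F)=\int\mathbb E|D_xF(\eta)|^3dx,$$
$$\Gamma(F)=\sup_{t\text{-pairs}}\iint\mathbb E\Big[|D^2_{xy}F(\eta)|\,\max\{|D_xF(\eta')|,|D_xF(\eta'+y)|\}^2\Big]dx\,dy .$$

*Proof.* For a $t$-pair put $T_{x,t}=D_xF(\eta)D_xF(\eta')$. Apply Lemma 5 to $\operatorname{Cov}(g(F),F)$ and to $\operatorname{Var}F$. Since $|D_xg(F)-g'(F)D_xF|\le\frac12(D_xF)^2$, Hölder's inequality gives
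$$\big|\mathbb E[(F-\mathbb EF)g(F)]-\operatorname{Var}F\;\mathbb Eg'(F)\big|\le\tfrac12\Lambda(F)+\int_0^1\!\!\int\big|\operatorname{Cov}(g'(F(\eta)),T_{x,t})\big|\,dx\,dt.\tag{3}$$

Fix $t$ and regard $(\pi_0,\pi_1,\pi_2)$ as one Poisson process with three colours. Apply Lemma 5 to this process, with interpolation parameter $s$. Evaluate $T_{x,t}$ on the first copy, and let $\eta^\circ$ be the points of colours $0$ and $1$ in the second copy. Then $(\eta,\eta^\circ)$ is an $s$-pair and $(\eta',\eta^\circ)$ is an $st$-pair.

Adding a point of colour $2$ does not change $g'(F)$. For the other two colours, the product rule gives
$$tD_{(y,0)}T_{x,t}+(1-t)D_{(y,1)}T_{x,t}=D^2_{xy}F(\eta)\,D_xF(\eta')+t\,D_xF(\eta+y)\,D^2_{xy}F(\eta').$$
Also $|D_yg'(F)|\le|D_yF|$. So the absolute covariance in (3) is at most
$$\int_0^1\!\!\int\mathbb E\Big[|D_yF(\eta^\circ)|\Big(|D^2_{xy}F(\eta)|\,|D_xF(\eta')|+t\,|D^2_{xy}F(\eta')|\,|D_xF(\eta+y)|\Big)\Big]dy\,ds .$$
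In each product, apply $uv\le(u^2+v^2)/2$ to the two first differences, and integrate over $x$. In the terms containing $D_yF(\eta^\circ)^2$, exchange $x$ and $y$. The result is at most $(1+t)\Gamma(F)$. Integrating over $t$ finishes the proof. $\square$

Say that $S$ *dominates* $F$ if $|D_xF|\le D_xS$ and $|D^2_{xy}F|\le D^2_{xy}S$ for every configuration and all distinct $x,y$ outside it.

**Proposition 7.** *Let $b>0$, and let $S$ be a functional with $DS\ge0$ and $D^2S\ge0$. There is a function $\Theta$ such that $\mathcal E(F(\eta_\lambda))\le\Theta(\lambda)$ for all $\lambda\le b$ and all $F$ dominated by $S$, and*
$$\frac1b\int_0^b\Theta(\lambda)\,d\lambda\le2bI,\qquad I=\int\mathbb E\big(D_xS(\eta_{2b})\big)^3dx .$$

*Proof.* The function $w_x=D_xS$ is nonnegative and increasing in the configuration. Hence $\Lambda\le bI$ at each intensity $\lambda\le b$.

Let $\zeta$ be an independent Poisson process of intensity $b\mu$, and put
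$$h(\lambda)=\int\mathbb E\big[w_x(\eta_\lambda)\,w_x(\eta_\lambda\cup\zeta)^2\big]dx .$$
Any $t$-pair $(\eta_\lambda,\eta')$ can be realized with $\eta'\subset\eta_\lambda\cup\zeta$. For nonnegative increasing $u,v$ we have $D_y(uv)(V)\ge D_yu(V)\,v(V+y)$. Therefore, by (1),
$$\Gamma\le b^2\iint\mathbb E\big[D_yw_x(\eta_\lambda)\,w_x((\eta_\lambda\cup\zeta)+y)^2\big]dx\,dy\le b^2h'(\lambda).$$
Take $\Theta=\frac12bI+\frac32b^2h'$ and use $0\le h\le I$ on $[0,b]$. $\square$

For the Kolmogorov distance we split off a conditionally independent sum.

**Lemma 8.** *Let $F=G+H$ with $H=\sum_ih_i$, where $G$ is measurable with respect to a $\sigma$-field $\mathcal G$. Suppose that, given $\mathcal G$, the $h_i$ are independent, centred and bounded by $\kappa$. Suppose that the variables $v_i=\mathbb E[h_i^2\mid\mathcal G]$ are independent, and that $v=\sum\mathbb Ev_i>0$. Then $\operatorname{Var}F=\operatorname{Var}G+v$ and, with an absolute constant,*
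$$d_K(F)\le C\big(\kappa v^{-1/2}+\mathcal E(G)\,v^{-3/2}\big).$$

*Proof.* The variance identity is immediate. Assume $\mathbb EG=0$, and let $Z$ be an independent standard normal variable. Put $v^*=\sum v_i$, so that $\operatorname{Var}v^*\le\kappa^2v$.

Given $\mathcal G$, the Kolmogorov distance between $H$ and $\sqrt vZ$ is at most $C\kappa/\sqrt v+C|v^*-v|/v$. This follows from the classical Berry–Esseen theorem if $v^*\ge v/2$, and is trivial otherwise. Hence $F$ and $G+\sqrt vZ$ are within Kolmogorov distance $C\kappa/\sqrt v$.

Fix $a\in\mathbb R$ and let $\phi(u)=\mathbb P(u+\sqrt vZ\le a)$, so that $\|\phi'''\|_\infty\le Cv^{-3/2}$. Let $Z'$ be an independent centred normal variable with variance $\operatorname{Var}G$. Put $g_\theta(u)=\mathbb E\phi'(\sqrt\theta u+\sqrt{1-\theta}Z')$. Gaussian integration by parts gives
$$\frac d{d\theta}\mathbb E\phi(\sqrt\theta G+\sqrt{1-\theta}Z')=\frac{\mathbb E[Gg_\theta(G)]-\operatorname{Var}G\;\mathbb Eg_\theta'(G)}{2\sqrt\theta}.$$
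Since $\|g_\theta''\|_\infty\le\theta\|\phi'''\|_\infty$, we get $|\mathbb E\phi(G)-\mathbb E\phi(Z')|\le C\mathcal E(G)v^{-3/2}$. $\square$

In our applications, $h_i$ depends only on the configuration in a ball $B_i$, and these balls are disjoint. Then
$$|D_xH|\le2\kappa\sum_i\mathbf 1\{x\in B_i\},\qquad|D^2_{xy}H|\le4\kappa\sum_i\mathbf 1\{x,y\in B_i\}.\tag{4}$$

## 3. Proof of Theorem 1

### Part (a)

Let $f_j(V)$ and $z_j(V)$ be the dimensions of the spaces of $j$-chains and $j$-cycles of $\Delta(V)$. Rank–nullity gives
$$\beta_k=z_k+z_{k+1}-f_{k+1},\qquad 0\le D_xz_j\le D_xf_j .$$
The cycle spaces of $\Delta(V+x)$ and $\Delta(V+y)$ lie in that of $\Delta(V+x+y)$, and their intersection is that of $\Delta(V)$. Hence $D^2_{xy}z_j\ge0$. Likewise $D^2_{xy}f_j\ge0$. Thus
$$S=z_k+z_{k+1}+f_{k+1}\quad\text{dominates }\beta_k,\qquad\text{and}\quad D_xS\le2\deg(x).\tag{5}$$
By the Mecke formula, $2bI\le8\,\mathbb E\sum_{x\in\eta_{2b}}\deg(x)^3$. Proposition 7 and (2) give the inequality.

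An added point has a Poisson number $N$ of neighbours, of mean at most $2b\nu$, and $\deg(x)\le(1+N)^{k+1}$. This gives the last assertion.

### Part (b)

Let $R$ bound the range of $\varphi_1$. Choose a ball $A$ and an integer $m$ such that, with positive probability, $|\eta_\lambda\cap A|\le m$ and $\beta_k(\Delta(\eta_\lambda\cap A))>0$. This property does not depend on $\lambda>0$. For large $n$, a maximal packing gives at least $cn$ disjoint balls $B_i\subset\mathbb X$, each the $R$-neighbourhood of an image $A_i$ of $A$ under the group.

Call $i$ *good* if $B_i\setminus A_i$ contains no point and $A_i$ contains at most $m$. Let $X_i=\beta_k(\Delta(\eta_\lambda\cap A_i))$ and
$$h_i=\mathbf 1\{i\text{ good}\}\big(X_i-\mathbb E[X_i\mid i\text{ good}]\big).$$
Let $\mathcal G$ record the good indices, the points outside the good $A_i$, and the marks of sets of those points. Betti numbers add over components, so $G=\beta_k-\sum h_i$ is $\mathcal G$-measurable.

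Given that $i$ is good, both $X_i=0$ and $X_i>0$ have probability bounded below, uniformly in $\lambda\in[a,b]$. So Lemma 8 applies with $\kappa\le C$ and $v\ge cn$. In particular $\sigma_\lambda^2\ge cn$, and the Wasserstein bound follows from (a).

By (4), $G$ is dominated by $S+2\kappa\sum_i|V\cap B_i|^2$, which does not depend on $\lambda$. Proposition 7 gives $\mathcal E(G)\le\Theta(\lambda)$ with $\int_0^b\Theta\le Cn$. Lemma 8 now gives the Kolmogorov bound.

Finally, $\sigma_\lambda^2\le Cn$ by Lemma 5. By Chebyshev's inequality, the integer-valued variable $\beta(\lambda)$ has an atom of mass at least $cn^{-1/2}$. This proves the lower bound.

### Part (c)

The functions $s_n(\lambda)=\mathbb ES(\eta_\lambda)/n$ are convex and vanish at $0$. Their derivatives are locally bounded, uniformly along the sequence. Pass to a subsequence along which they converge to a convex function $s$; this is the only use of a subsequence. It suffices to treat points $\lambda>0$ at which $s$ is differentiable and $\sigma_\lambda^2\ge cn$.

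Fix $\delta\in(0,1)$ and put $\omega=s_n'(\lambda+\delta)-s_n'(\lambda)$. By (a), some $\lambda'\in[\lambda,\lambda+\delta]$ satisfies $\sigma_{\lambda'}^3d_W(\beta(\lambda'))\le Cn/\delta$. Couple $\eta_\lambda\subset\eta_{\lambda'}$. Adding the extra points one at a time, (5) gives
$$|D_x\beta_k(\eta_{\lambda'})-D_x\beta_k(\eta_\lambda)|\le Y_x:=D_xS(\eta_{\lambda'})-D_xS(\eta_\lambda).$$
We have $\int\mathbb EY_x\,dx\le n\omega$ and $\int\mathbb EY_x^3\,dx\le Cn$. By Cauchy–Schwarz, $\int\mathbb EY_x^2\,dx\le Cn\sqrt\omega$. Lemma 5, for the two colours $\eta_\lambda$ and $\eta_{\lambda'}\setminus\eta_\lambda$, yields
$$\operatorname{Var}(\beta(\lambda')-\beta(\lambda))\le Cn(\sqrt\omega+\delta).$$
If $\omega$ and $\delta$ are small, it follows that $\sigma_{\lambda'}\ge\sigma_\lambda/2$ and
$$d_W(\beta(\lambda))\le C\big(\omega^{1/4}+\delta^{1/2}+\delta^{-1}n^{-1/2}\big).$$
By convexity, $\limsup_n\omega\le s'_+(\lambda+\delta)-s'(\lambda)$. Let $n\to\infty$ and then $\delta\to0$.

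### Part (d)

By Gallager's theorem [7], there are arbitrarily large binary $(N/2)\times N$ matrices, with three ones per column and six per row, whose nonzero kernel vectors all have at least $cN$ ones.

Build a 2-dimensional complex $Y$ as follows. Take disjoint cycles of length three, one for each row. Fix a triangulated sphere with three holes whose boundary is an induced subcomplex consisting of three such cycles. For each column, glue in a copy of it along the cycles of the three corresponding rows.

The complex $Y$ has bounded degrees and $m\asymp N$ vertices. A 2-cycle over $\mathbb F_2$ contains each glued surface entirely or not at all, so 2-cycles correspond to kernel vectors. Hence $z_2(Y)\ge cm$, and every nonzero 2-cycle uses at least $cm$ vertices.

Let $\mathbb X=\operatorname{Vert}(Y)\times[0,1]$, and let $\mu$ be $\theta$ times the product of counting and Lebesgue measure. For $j\le3$, let $\varphi_j$ be the indicator that the set of first coordinates is a simplex of $Y$. Higher simplices do not affect $\beta_2$, so we may use the same rule for all $j$. A point sharing its first coordinate with another point then has a cone as its link, and deleting it preserves the homotopy type. Thus
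$$\beta(1)=z_2(Y[O]),$$
where $Y[O]$ is the subcomplex induced by the set $O$ of occupied vertices. Each vertex lies in $O$ independently with probability $u=1-e^{-\theta}$.

By continuity, choose $u$ with $\mathbb P(\beta(1)=0)=1/2$. This atom forces $d_K\ge1/4$.

If $\beta(1)>0$, then $|O|\ge cm$. If $\beta(1)=0$, then $m-|O|\ge cm$, since deleting a vertex lowers $z_2$ by a bounded amount. Markov's inequality gives $c\le u\le1-c$. So $\nu$ is bounded and $n\asymp m$.

Deleting any vertex of a 2-cycle lowers $z_2$. Therefore
$$\operatorname{Cov}(\beta(1),|O|)=(1-u)\,\mathbb E\sum_{x\in O}\big(z_2(Y[O])-z_2(Y[O\setminus\{x\}])\big)\ge cm .$$
Since $\operatorname{Var}|O|\le m$, Cauchy–Schwarz gives $\sigma_1^2\ge cm$. $\square$

## 4. Proof of Theorem 2

Constants here depend only on $d$ and $p$. Both distances are bounded, so we may take $L$ large.

We use the following consequence of the $L^1$ Poincaré inequality [15]. If a Lipschitz function $g$ on a cube $\Omega\subset\mathbb R^D$ of side $a$ vanishes on a fraction $\theta>0$ of its volume, then
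$$\int_\Omega|g|\le C_D\,\frac a\theta\int_\Omega|\nabla g|.\tag{6}$$
Indeed, its mean $\bar g$ satisfies $\theta|\Omega||\bar g|\le\int|g-\bar g|\le C_Da\int|\nabla g|$.

### 4.1 First differences

Let $\mathsf G_r(V)$ be the graph joining points of $V$ at distance at most $r$. Let $k_r(V)$ be its number of components minus one, with $k_r(\emptyset)=0$. By Kruskal's algorithm, $k_r$ counts the tree edges longer than $r$. Thus, with $\ell=\operatorname{diam}W$,
$$M(V)=\int_0^\ell k_r(V)\,d(r^p).$$
For $V\neq\emptyset$ we have $D_xk_r(V)=1-c_r(x,V)$, where $c_r(x,V)$ counts the components meeting $B(x,r)$. Packing balls of radius $r/2$ gives $c_r\le3^d$. Hence $Dk_r$ and $D^2k_r$ are bounded.

Fix $x\in W$. For an integer $1\le j\le\ell$, let $E_j(\eta)$ be the event that some $w\in W\cap B(x,2j)$ has no point of $\eta$ within distance $j/4$. Let $E_0$ be the sure event, and let $J(\eta)$ be the largest $j$ for which $E_j(\eta)$ occurs. The event $E_j$ is determined in $B(x,3j+1)$. Covering $W\cap B(x,2j)$ by boundedly many balls of radius $j/8$ centred in $W$ gives
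$$\mathbb P(E_j)\le Ce^{-cj^d}.\tag{7}$$

Suppose that $1\le r\le\ell$, that $E_{\lfloor r\rfloor}(\eta)$ fails, and that $\eta\subset V\subset W$. Choose $u_0\in\eta$ within $r/4$ of $x$. For any $u\in V\cap B(x,r)$, a point of $\eta$ within $r/4$ of $(x+u)/2$ is within $r$ of both $u$ and $u_0$. So $c_r(x,V)=1$ and $D_xk_r(V)=0$. Consequently,
$$|D_xM(V)|\le C\,(J(\eta)+1)^p\qquad\text{for all finite }V\text{ with }\eta\subset V\subset W.\tag{8}$$
In particular, $\Lambda(M)\le Cn$ and $\mathbb E(D^2_{xy}M)^2\le C$.

### 4.2 Second differences

**Lemma 9.** *Let $(\eta,\eta')$ be a $t$-pair, let $\rho\ge1$, and let $\mathcal A$ be an event determined by the pair in $B(x,\rho)$. Then*
$$\int_W\mathbb E\big[|D^2_{xy}M(\eta)|\mathbf 1_{\mathcal A}\big]dy\le C\rho^d\,\mathbb P(\mathcal A)^{1/2}.$$

*Proof.* Let $r_0$ be the radius of a ball of volume $1/2$. The constant $r_1>\max(1,r_0)$ is chosen in Step 2, and $C_0$ is large compared with $r_1$.

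By Cauchy–Schwarz, the points $y$ with $|y-x|\le C_0\rho$ contribute at most $C\rho^d\,\mathbb P(\mathcal A)^{1/2}$. The event $\eta=\emptyset$ contributes at most $n\ell^pe^{-n/2}\,\mathbb P(\mathcal A)^{1/2}$. So assume $|y-x|>C_0\rho$ and $\eta\ne\emptyset$.

If $r<|x-y|$ and $D^2_{xy}k_r(\eta)\ne0$, then adding $y$ changes $c_r(x,\cdot)$. Hence
$$\text{two distinct components of }\mathsf G_r(\eta)\text{ each meet both }B(x,r)\text{ and }B(y,r).\tag{9}$$
We split the integral over $r$ into three ranges, and show that each contributes at most $C\,\mathbb P(\mathcal A)^{1/2}$.

**Step 1: $r\le r_0$.** Event (9) gives a self-avoiding path from $x$, with steps of length at most $r_0$, through at least $|x-y|/r_0-1$ points of $\eta$. The expected number of such paths through $m$ points is at most $2^{-m}$. So (9) has probability at most $Ce^{-c|x-y|}$. Apply Cauchy–Schwarz and integrate.

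**Step 2: $r_1\le r\le\ell$.** By Cauchy–Schwarz it suffices to prove
$$\mathbb P\big(\eta\neq\emptyset,\ D^2_{xy}k_r(\eta)\ne0\big)\le Ce^{-c\max(r,|x-y|)}.\tag{10}$$
If $r\ge|x-y|$, the event implies $E_{\lfloor r\rfloor}(\eta)$, and (7) applies.

Otherwise (9) holds. Let $N_1,N_2$ be the closed $r/2$-neighbourhoods in $W$ of the two components. They are connected and disjoint. Let $O$ be the component of $W\setminus N_1$ containing $N_2$. The closed sets $\overline O$ and $W\setminus O$ are connected and cover $W$. A cube is unicoherent [20, §9.1], which means that the intersection $\gamma$ of two such sets is connected.

Each point of $\gamma$ is at distance exactly $r/2$ from the first component, and hence at distance at least $r/2$ from all of $\eta$. A segment joining the two components inside $B(x,r)$ must meet $\gamma$. The same holds in $B(y,r)$.

Tile $W$ by congruent cubes of diameter between $r/8$ and $r/4$. The cubes meeting $\gamma$ contain no point of $\eta$. They include a chain of $m=\lceil|x-y|/(3r)\rceil$ distinct, successively touching cubes, the first of which meets $B(x,r)$. The probability that such an empty chain exists is at most $C(3^de^{-cr^d})^m$. This proves (10) when $r_1$ is large.

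**Step 3: $r_0\le r\le r_1$.** This range includes the critical radius of percolation, and we use no decay estimate in it.

Condition on the pair in $B(x,\rho+r_1)$. For distinct $u,v\in\eta\cap B(x,r_1)$ and $V\ni u,v$, put
$$\tau_{uv}(V)=\int_{r_0}^{r_1}\mathbf 1\{u,v\text{ are not connected in }\mathsf G_r(V)\}\,dr .$$
Under (9), adding $y$ connects some such pair. Therefore
$$\int_{r_0}^{r_1}|D^2_{xy}k_r(\eta)|\,d(r^p)\le C\sum_{u,v}|D_y\tau_{uv}(\eta)|.\tag{11}$$

Fix $u,v$ and write $\tau=\tau_{uv}$. The number $r_0+\tau$ is the minimum, over paths from $u$ to $v$, of the longest edge, truncated to $[r_0,r_1]$. It is thus Lipschitz in the positions of the points. Almost surely all distances are distinct and differ from $r_0$ and $r_1$. Then $r_0+\tau$ is locally either constant or the length of one edge. Writing $\nabla_z$ for the gradient in the position of $z$, we obtain
$$\sum_{z\in\eta\setminus\{u,v\}}|\nabla_z\tau(\eta)|\le2\qquad\text{a.s.}\tag{12}$$

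Tile $W$ by congruent cubes of side between $3r_1$ and $6r_1$. Those disjoint from $B(x,\rho+r_1)$ cover all the remaining $y$. Let $Q$ be one of them and put $\omega=\eta\setminus Q$. We claim that
$$\int_Q\mathbb E\big[|D_y\tau(\eta)|\,\big|\,\omega\big]dy\le C\,\mathbb E\Big[\sum_{z\in\eta\cap Q}|\nabla_z\tau(\eta)|\,\Big|\,\omega\Big].\tag{13}$$

For finite $Y\subset Q$ let $g(Y)=\tau(\omega)-\tau(\omega\cup Y)$. This function has three properties.

1. It is nonnegative and increasing in $Y$.
2. It vanishes if $Y$ lies in the open concentric cube with one third of the side, because $Y$ is then farther than $r_1$ from $\omega$.
3. There is $m=m(d)$ such that every $Y$ has a subset $Y'$ with $|Y'|\le m$ and $g(Y')=g(Y)$.

To prove the third property, suppose $g(Y)>0$ and put $r=r_0+\tau(\omega\cup Y)<r_1$. Take a path from $u$ to $v$ in $\mathsf G_r(\omega\cup Y)$ with the fewest edges. Its nonconsecutive vertices are more than $r_0$ apart, so only boundedly many lie in $Q$. Let $Y'$ consist of those vertices.

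Properties 1 and 3 give
$$|D_y\tau(\eta)|\le g((\eta\cap Q)+y)\le\sum_{Y\subset\eta\cap Q,\ |Y|\le m}g(Y+y).$$
Regard $g$ also as a function of tuples. By the Mecke formula and monotonicity, the left side of (13) is at most
$$\sum_{j=0}^m\frac1{j!}\int_{Q^{j+1}}g\le C\int_{Q^{m+1}}g .$$
By property 2, $g$ vanishes on at least a fraction $3^{-d(m+1)}$ of the cube $Q^{m+1}$. So (6) bounds the last integral by $C\int_{Q^{m+1}}\sum_i|\nabla_{z_i}g|$. With probability at least $c$, the set $\eta\cap Q$ has exactly $m+1$ points, and these are then independent and uniform. This proves (13).

Sum (13) over $Q$ and use (12). The conditional expectation of $\int|D_y\tau_{uv}(\eta)|\,dy$, over the remaining $y$, is at most $C$. By (11), this range contributes at most
$$C\,\mathbb E\big[|\eta\cap B(x,r_1)|^2\mathbf 1_{\mathcal A}\big]\le C\,\mathbb P(\mathcal A)^{1/2}.\qquad\square$$

Apply Lemma 9 with $\mathcal A=E_j(\eta')$ and $\rho=3j+1$. By (7), uniformly in $x$ and $t$,
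$$\int_W\mathbb E\big[|D^2_{xy}M(\eta)|\,(J(\eta')+1)^{2p}\big]dy\le C\sum_{j\ge0}(j+1)^{2p+d}e^{-cj^d}\le C.\tag{14}$$
With (8), this gives $\Gamma(M)\le Cn$. By Proposition 6, $\mathcal E(M)\le Cn$.

### 4.3 Variance and Kolmogorov distance

Choose at least $cn$ disjoint balls $B_i=B(o_i,2)\subset W$. Call $i$ *good* if $\eta\cap B_i$ consists of

- one point $x_i\in B(o_i,1/4)$, and
- a subset $Y_i$ of the shell $\{w:1\le|w-o_i|\le2\}$ that comes within $1/4$ of every point of the shell.

This event has a fixed positive probability.

For good $i$ put $\delta_i=\operatorname{dist}(x_i,Y_i)\in[3/4,5/4]$. If $r<\delta_i$, then $x_i$ is isolated in $\mathsf G_r$. If $r\ge\delta_i$, then $Y_i$ is connected in $\mathsf G_r$, because the shell is connected for $d\ge2$. Moreover, any $u\notin B_i$ within $r$ of $x_i$ is within $r-3/4+1/4$ of $Y_i$, because the segment from $x_i$ to $u$ crosses the shell. So $c_r(x_i,\eta\setminus\{x_i\})=\mathbf 1\{r\ge\delta_i\}$.

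Removing the points $x_i$ one at a time therefore gives
$$M(\eta)=M(\eta^-)+\sum_{i\text{ good}}\delta_i^p,\qquad\eta^-=\eta\setminus\{x_i:i\text{ good}\}.$$
Let $\mathcal G$ be generated by $\eta^-$ and the set of good indices. Given $\mathcal G$, the $x_i$ are independent and uniform in their balls, and each $\delta_i^p$ has positive variance. Put $h_i=\delta_i^p-\mathbb E[\delta_i^p\mid\mathcal G]$ for good $i$, and $h_i=0$ otherwise. The variables $h_i$ and $v_i$ are fixed bounded functions of the translated configuration $(\eta\cap B_i)-o_i$. So Lemma 8 applies with $v\ge cn$.

Hence $\operatorname{Var}M\ge cn$, and (2) gives the Wasserstein bound. For $G=M-\sum h_i$, the estimates (4), (7), (8) and (14) give $\Lambda(G)+\Gamma(G)\le Cn$. Proposition 6 and Lemma 8 give the Kolmogorov bound. $\square$

## 5. Proof of Theorem 3

Let $S_r$ be the functional (5) for the complex $K_r$. Then $\int_0^RS_r\,dr$ dominates $P$. Fix $x\in W$ and put
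$$\Psi(V)=\int_0^RD_xS_r(V)\,dr,\qquad w(V)=\big(1+|V\cap B(x,R+1)|\big)^{k+1}.$$
Then $|D^2_{xy}P|\le D_y\Psi$ and $|D_xP|\le Cw$. Also $w(V+y)\le Cw(V)$, and $D_xS_r\le2w$ for $r\le R+1$.

Let $\zeta$ be an independent copy of $\eta$. We will show that
$$\mathbb E\Big[w(\eta\cup\zeta)^2\int_WD_y\Psi(\eta)\,dy\Big]\le C(\log n)^{1/d}.\tag{15}$$

**A gradient bound.** The number $D_xz_j$ is the dimension of the projection of the cycle space of $K_r(V+x)$ onto the coordinates of the simplices containing $x$. It can only increase when simplices are added. The same is therefore true of $D_xS_r$.

Obtain $V'$ from $V$ by moving each point by at most $\varepsilon\le1/2$. Identifying corresponding vertices, $K_r(V'+x)\subset K_{r+2\varepsilon}(V+x)$. Hence
$$\Psi(V')\le\int_{2\varepsilon}^{R+2\varepsilon}D_xS_r(V)\,dr\le\Psi(V)+4\varepsilon w(V).$$
So $\Psi$ is Lipschitz in the positions of any fixed number of points. Moving every point in the direction of its gradient gives
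$$\sum_{z\in\eta}|\nabla_z\Psi(\eta)|\le4w(\eta)\qquad\text{a.s.}\tag{16}$$

**Proof of (15).** The Lipschitz function $y\mapsto D_y\Psi(\eta)$ vanishes when $y$ is farther than $R$ from $\eta+x$. Tile $W$ by cubes of side between $a$ and $2a$, where $a=C_1(\log n)^{1/d}$.

Each cube contains at least $ca^d$ disjoint balls of radius $R+1$ that avoid $x$. These balls are independently empty, each with a fixed positive probability. If one is empty, the function vanishes on the concentric unit ball. Take $C_1$ large. By the Chernoff bound, outside an event of probability $n^{-2}$, the function vanishes on a fixed fraction of every cube.

Since $\int_WD_y\Psi(\eta)\,dy\le Cn\,w(\eta)$, Cauchy–Schwarz shows that the exceptional event contributes at most $C$ to (15). On its complement, apply (6) in each cube. By monotonicity of $w$ and the Mecke formula, the contribution is at most
$$Ca\,\mathbb E\int_Ww((\eta+y)\cup\zeta)^2\,|\nabla_y\Psi(\eta+y)|\,dy=Ca\,\mathbb E\Big[w(\eta\cup\zeta)^2\sum_{z\in\eta}|\nabla_z\Psi(\eta)|\Big].$$
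By (16), this is at most $Ca$, which proves (15).

**Conclusion.** Any $t$-pair can be realized with $\eta'\subset\eta\cup\zeta$. So (15) gives $\Lambda(P)+\Gamma(P)\le Cn(\log n)^{1/d}$.

The functional $P$ vanishes on the empty set, is bounded on sets of bounded size, and adds over sets more than $R$ apart. The construction in the proof of Theorem 1(b) therefore gives $P=G+H$ as in Lemma 8, with $\kappa\le C$ and $v\ge cn$. By (4) and (15), also $\Lambda(G)+\Gamma(G)\le Cn(\log n)^{1/d}$. Apply Proposition 6, (2) and Lemma 8. $\square$

## 6. Proof of Theorem 4

Give each element independent unit-rate Poisson arrivals on $[0,\infty)$. If its first arrival is at time $s$, give it the weight $1-e^{-s}$. Let $A_t$ be the set of elements that have arrived by time $t$. By the greedy algorithm, $X$ is the uniform limit, as $T\to\infty$, of
$$F=\int_0^T(q-\operatorname{rk}A_t)\,e^{-t}\,dt .$$
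This is a functional of the arrivals in $[0,T]$. It satisfies $-1\le DF\le0$, and $D^2F\ge0$ by submodularity of the rank.

The function $\phi(t)=\mathbb E\operatorname{rk}A_t$ is increasing and concave, with $\phi(0)=0$ and $\phi\le q$. Multiplying the arrival rate by $\lambda$ replaces $\phi(t)$ by $\phi(\lambda t)$. So (1), applied once and then twice, gives
$$\Lambda(F)\le\int_0^Tt\phi'(t)e^{-t}dt\le q,\qquad\Gamma(F)\le\int_0^Tt^2|\phi''(t)|e^{-t}dt\le\int_0^Tt|\phi''(t)|\,dt\le q .$$
Proposition 6 and (2) give the first inequality on letting $T\to\infty$.

For the variance, let $U_e$ be the weight of $e$, and let $p_e$ be the probability that $e$ lies in the minimal basis. Thus $\sum p_e=q$. The function $\psi_e(u)=\mathbb E[X\mid U_e=u]$ is increasing, concave and 1-Lipschitz, with $\psi_e(1)-\psi_e(0)=p_e$. So $\psi_e-\psi_e(0)$ is at most $p_e/4$ on $[0,p_e/4]$ and at least $p_e/2$ on $[1/2,1]$. Hence $\operatorname{Var}\psi_e(U_e)\ge p_e^3/128$. By orthogonality and convexity,
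$$\operatorname{Var}X\ge\sum_e\operatorname{Var}\psi_e(U_e)\ge\frac{q^3}{128m^2}.\qquad\square$$
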